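\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{url}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}

\title[Irrationality of Lambert subseries]{The irrationality of arbitrary subseries of a Lambert series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\allowdisplaybreaks

\begin{document}

\begin{abstract}
Erd\H{o}s raised the question of whether the number
\begin{align*}
\sum_{d\in A} \frac{1}{t^d-1}
\end{align*}
can be rational, where $t\geq 2$ is an integer and $A$ is an infinite set of positive integers. We prove that it is irrational for every $A$ when $t\geq 100$, and for every $t$ when the number of prime factors of the elements of $A$ tends to infinity. Assuming a uniform prime tuples conjecture, we show that rational values occur if and only if $t=2$. This disproves (conditionally) a conjecture of Erd\H{o}s and Graham.
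\end{abstract}

\maketitle

\section{Introduction}

For an integer $t\geq 2$ and a set $A$ of positive integers, put
\begin{align*}
\alpha_t(A) = \sum_{d\in A}\frac{1}{t^d-1}.
\end{align*}
When $A$ contains every positive integer this equals $\sum_n \tau(n)/t^n$, which Erd\H{o}s \cite{Erdos1948} showed to be irrational. He later remarked \cite[p. 222]{Erdos1968} that he knew of no $t$ and no infinite $A$ for which $\alpha_t(A)$ is rational, although he thought it likely that examples exist. Erd\H{o}s and Graham \cite[p. 62]{EG1980} conjectured that there is no example with $t=2$ (see also \cite[p. 105]{Erdos1988})\footnote{This is Problem 257 at \url{https://www.erdosproblems.com/257}}.

Irrationality is known for sets that are very thin or have special structure. Erd\H{o}s \cite{Erdos1968} treated pairwise coprime sets with $\sum_{d\in A}1/d<\infty$, and indicated that coprimality can be dispensed with. Arithmetic progressions are covered by work of Borwein \cite{Bor1991}, periodic sets by Luca and Tachiya \cite{LT2014}, and certain multiplicatively defined sets by Duverney and Tachiya \cite{DT2019}. When $A$ is the set of primes one obtains $\sum_n\omega(n)/t^n$. Pratt \cite{Pratt2024} proved this number irrational under a prime tuples conjecture, and Tao and Ter\"av\"ainen \cite{TT2025} removed the hypothesis by means of correlation estimates for multiplicative functions. In the other direction, Kova\v{c} and Tao \cite{KT2025} obtained rational sums by merging subseries in several different bases. To our knowledge, the question has not been decided in any single base, even conditionally.

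Our main result decides it, unconditionally, in all but finitely many bases.

\begin{theorem}\label{thm:large}
Let $t\geq 100$ be an integer. Then $\alpha_t(A)$ is irrational for every infinite set $A$ of positive integers. More generally, if $a_1,a_2,\ldots$ are integers with $0\leq a_d\leq t/100$, infinitely many of them nonzero, then
\begin{align}\label{eq:alpha}
\alpha=\sum_{d\geq 1}\frac{a_d}{t^d-1}
\end{align}
is irrational.
\end{theorem}

Some restriction on the signs of the $a_d$ is needed, since $\sum_d \mu(d)/(t^d-1)=1/t$. The bound $t/100$ is best possible up to the constant: the sums with $0\leq a_d\leq t$ fill an interval containing $1/t$, which is not a finite sum of this form.

The same method applies in every base to sets that avoid the almost primes.

\begin{theorem}\label{thm:Omega}
Let $A$ be an infinite set of positive integers such that $\Omega(d)\to\infty$ as $d\to\infty$ in $A$. Then $\alpha_t(A)$ is irrational for every integer $t\geq 2$.
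\end{theorem}

Thus the conjecture of Erd\H{o}s and Graham holds for all infinite subsets of a fixed set of density one, for instance $\{d\geq 3:\Omega(d)\geq \frac12\log\log d\}$.

To go further we assume, as in \cite{Pratt2024}, a conjecture on prime tuples. Given distinct linear forms $L_k(m)=b_km+c_k$, $1\leq k\leq K$, write $\omega_{\mathcal L}(p)$ for the number of residues $m$ modulo $p$ with $p\mid L_1(m)\cdots L_K(m)$. The family $\mathcal L=\{L_k\}$ is \emph{admissible} if $\omega_{\mathcal L}(p)<p$ for all primes $p$, and its singular series is
\begin{align*}
\mathfrak S(\mathcal L)=\prod_p\Big(1-\frac{\omega_{\mathcal L}(p)}{p}\Big)\Big(1-\frac1p\Big)^{-K}.
\end{align*}

\begin{conjecture}[Uniform prime tuples conjecture]\label{conj:HL}
There is a constant $\eta\in(0,1)$ such that, as $y\to\infty$,
\begin{align*}
\#\{y<m\leq 2y: L_1(m),\ldots,L_K(m)\textup{ prime}\}\sim\mathfrak S(\mathcal L)\sum_{y<m\leq 2y}\prod_{k\leq K}\frac{1}{\log L_k(m)},
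\end{align*}
uniformly over admissible families with $K\leq(\log\log y)^3$ and integer coefficients $1\leq b_k,c_k\leq y^{\eta}$.
\end{conjecture}

The range of $K$ is that of \cite[Conjecture 1.3]{Kup2023}, which concerns monic forms. We ask for more uniformity than \cite[Conjecture 1.2]{Pratt2024}, because we must control $\tau$ rather than $\omega$. In return we obtain a complete answer to the question of Erd\H{o}s.

\begin{theorem}\label{thm:cond}
Assume Conjecture \ref{conj:HL}.
\begin{enumerate}
\item If $t\geq 3$, then $\alpha_t(A)$ is irrational for every infinite set $A$.
\item For every sufficiently large integer $m$ there is an infinite set $A$ such that
\begin{align*}
\sum_{d\in A}\frac{1}{2^d-1}=\frac{1}{2^m}.
\end{align*}
\end{enumerate}
\end{theorem}

We stress that Theorem \ref{thm:cond} is conditional. For general $A$, the bases $2\leq t\leq 99$ remain open without Conjecture \ref{conj:HL}.

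All three proofs compare two tails of the series in base $t$, an approach that goes back to \cite{Erdos1948,Erdos1968}. From \cite{Pratt2024} we take the device of choosing $n$ so divisible that $n+k=k(n/k+1)$, and then controlling the cofactors $n/k+1$. For the unconditional results we do this with a product of Selberg sieves whose levels decrease with $k$. Such weights were used by Tao and Ter\"av\"ainen \cite{TT2025}, and refined by Lau \cite{Lau2026}, to find $n$ for which every $n+k$ has few prime factors. Averaging $\tau$ against Selberg weights is an idea of Selberg (see \cite{HB1997}). We also recall that the positivity in \eqref{eq:T0} below, and the greedy algorithm as a test for rational subsums, appear in online notes of W.~Cook on Problem 257. The new ingredients are the two successive applications of the sieve in Section \ref{sec:uncond}, which require no information about $A$, and the rigidity and non-termination arguments of Section \ref{sec:cond}.

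As usual, $\tau(n)$ counts the divisors of $n$, while $\omega(n)$ and $\Omega(n)$ count its prime factors without and with multiplicity. The functions of M\"obius, Euler and von Mangoldt are $\mu,\varphi$ and $\Lambda$. The letter $p$ denotes a prime. We write $(a,b)$ and $[a,b]$ for greatest common divisors and least common multiples, and $n\bmod d$ for the least nonnegative residue. Asymptotic notation refers to the limit $x\to\infty$, and implied constants may depend on anything described as fixed.

\section{Proof of Theorems \ref{thm:large} and \ref{thm:Omega}}\label{sec:uncond}

We deduce both theorems from one sieve result, Proposition \ref{prop:sieve}. For large $x$ set
\begin{align}\label{eq:params}
K=\lfloor(\log\log x)^2\rfloor,\qquad Q=((2K)!)^2,\qquad w=\exp((\log\log x)^4).
\end{align}
Call a positive integer \emph{rough} if it has no prime factor $\leq w$. If $Q\mid n$ and $k\leq K$, then every prime $p\leq 2K$ divides $n/k$, so the two factors in $n+k=k(n/k+1)$ are coprime.

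\begin{proposition}\label{prop:sieve}
Fix positive numbers $u_1,u_2,\ldots$ with $\sum_k 1/u_k<1/6$ and $u_k\ll k^2$. For every large $x$ there is a random integer $n\in(x,2x]$ with the following properties:
\begin{enumerate}
\item\label{s1} $Q\mid n$, and $n/k+1$ is rough for every $1\leq k\leq K$,
\item\label{s2} $\EE\,\tau(n/k+1)\leq(1+o(1))(u_k+1)$, uniformly for $1\leq k\leq K$,
\item\label{s3} $\EE\sum_{k>K}(2/3)^k\tau(n+k)=o(1)$,
\item\label{s4} the probability that $\lfloor w\rfloor$ divides $n$ is $o(1)$.
\end{enumerate}
\end{proposition}

Let $\alpha$ be as in \eqref{eq:alpha}, with integers $0\leq a_d\leq t-1$, and put $f(N)=\sum_{d\mid N}a_d$, so that $\alpha=\sum_N f(N)/t^N$. For $n\geq 0$ define
\begin{align}\label{eq:T}
T(n)=\sum_{k\geq1}\frac{f(n+k)}{t^k}=\sum_{d\geq1}a_d\frac{t^{\,n\bmod d}}{t^d-1}.
\end{align}
The second expression follows by summing over the $k$ with $d\mid n+k$. The first shows that
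\begin{align}\label{eq:Tcong}
T(n)\equiv t^n\alpha \pmod 1.
\end{align}
We compare $T(n+j)$ with $T(j)$. The divisors of $n$ contribute equally to both, so
\begin{align}\label{eq:X}
T(n+j)-T(j)\leq X_j(n)\coloneqq\sum_{k\geq1}\frac{1}{t^k}\sum_{\substack{d\mid n+j+k\\ d\nmid n}}a_d.
\end{align}

\begin{lemma}\label{lem:gap}
Suppose $0\leq a_d\leq t-1$ and $\alpha$ is rational. There is a $j_0$ such that the following holds for every fixed $j\geq j_0$. If $x$ is large, $w$ is an integer with $a_w>0$, and $n$ is a positive integer that satisfies part \eqref{s1} of Proposition \ref{prop:sieve} and is not divisible by $w$, then $X_j(n)\geq1$.
\end{lemma}

\begin{proof}
Choose positive integers $j_0,\ell$ with $t^{j_0}(t^\ell-1)\alpha\in\ZZ$. For large $x$ we have $j\leq K$ and $\ell\mid Q$, so $T(n+j)-T(j)$ is an integer by \eqref{eq:Tcong}. In view of \eqref{eq:X}, it suffices to show that this integer is positive.

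Let $d_0$ be the least integer with $a_{d_0}>0$ and $d_0\nmid n$. Then $d_0\leq w$. If $d_0\mid n+i$ for some $1\leq i\leq j$, then $d_0\mid i$ because $n/i+1$ is rough, and so $d_0\mid n$. Hence $d_0$ divides none of $n,n+1,\ldots,n+j$, which means that $(n+j)\bmod d_0\geq j+1$. We now use the second expression in \eqref{eq:T}. The terms with $d<d_0$ cancel, and $j\bmod d\leq j$ for all $d$, so
\begin{align*}
T(n+j)-T(j)\geq\frac{t^{j+1}-t^j}{t^{d_0}-1}-\sum_{d>d_0}\frac{(t-1)t^j}{t^d-1}>\frac{t^{j+1}-2t^j}{t^{d_0}-1}\geq0.
\end{align*}
Here we used $t^d-1>t^{d-d_0}(t^{d_0}-1)$ for $d>d_0$.
\end{proof}

If infinitely many $a_d$ are nonzero, then there are arbitrarily large $x$ for which $w$ is an integer with $a_w>0$. We call such $x$ \emph{suitable}. By Lemma \ref{lem:gap} and part \eqref{s4} of Proposition \ref{prop:sieve}, if $\alpha$ is rational and $j\geq j_0$ is fixed, then
\begin{align}\label{eq:whp}
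X_j(n)\geq1\quad\text{with probability }1-o(1)
\end{align}
as $x\to\infty$ through suitable values. This holds for any sequence $(u_k)$ allowed in the proposition.

\begin{proof}[Proof of Theorem \ref{thm:large} assuming Proposition \ref{prop:sieve}]
Suppose that $\alpha$ is rational, and let $j_0$ be as in Lemma \ref{lem:gap}. Set
\begin{align*}
u_1=8,\quad u_2=32,\quad u_3=160,\quad u_4=600,\quad u_k=100k^2\ \ (k\geq5).
\end{align*}
Then
\begin{align*}
\sum_{k\geq1}\frac1{u_k}&<\frac18+\frac1{32}+\frac1{160}+\frac1{600}+\frac1{400}=\frac16,\\
\sum_{k\geq1}\frac{\tau(k)u_k(u_k+1)}{100^k}&<0.72+0.2112+0.05152+0.010818+0.002<1,
\end{align*}
where $0.002$ bounds the terms with $k\geq5$.

The first application of the sieve selects $j$. Since $\tau(n+k)=\tau(k)\tau(n/k+1)$ for $k\leq K$, parts \eqref{s2} and \eqref{s3} of Proposition \ref{prop:sieve} give
\begin{align*}
\EE\sum_{k\geq1}\frac{\tau(n+k)u_k}{100^k}\leq\sum_{k\geq1}\frac{\tau(k)u_k(u_k+1)}{100^k}+o(1).
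\end{align*}
We may therefore fix an integer $j\geq j_0$ such that
\begin{align}\label{eq:sigma}
\sigma\coloneqq\sum_{k\geq1}\frac{\tau(j+k)u_k}{100^k}<1.
\end{align}

For the second application, define $u'_{j+k}=u_k$ for $k\geq1$, and take $u'_1,\ldots,u'_j$ so large that $\sum_k1/u'_k<1/6$. Let $n$ be the random integer attached to $(u'_k)$ and to a suitable $x$, which now tends to infinity with $j$ fixed. If $j+k\leq K$, then every divisor of $j+k$ divides $n$. Thus $n+j+k$ has at most
\begin{align*}
\tau(j+k)\Big(\tau\Big(\frac{n}{j+k}+1\Big)-1\Big)
\end{align*}
divisors that do not divide $n$, and the expectation of this quantity is at most $(1+o(1))\tau(j+k)u_k$. We also have $a_d/t^k\leq100^{-k}$ for all $d$ and $k$. Using part \eqref{s3} for the terms with $j+k>K$, we find that $\EE X_j(n)\leq\sigma+o(1)$. But $X_j(n)$ is nonnegative, so \eqref{eq:whp} gives $\EE X_j(n)\geq1-o(1)$. This contradicts \eqref{eq:sigma}.
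\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Omega} assuming Proposition \ref{prop:sieve}]
Let $a_d$ be the indicator function of $A$, suppose that $\alpha$ is rational, and take $j=j_0$. Apply the proposition with $u_k=12k^2$. The expectation of $\sum_{k\geq1}(2/3)^k\tau(n+k)$ is bounded. By Markov's inequality there is a constant $C$ such that, with probability at least $1/2$,
\begin{align}\label{eq:taubound}
\tau(n+k)\leq C(3/2)^k\qquad\text{for all }k\geq1.
\end{align}
Fix $H$ so that $\sum_{k>H}C(3/2)^{j+k}2^{-k}<1$, and suppose that \eqref{eq:taubound} holds. If $k\leq H$, $d\mid n+j+k$ and $d\nmid n$, then $d$ has a prime factor in common with $n/(j+k)+1$, so $d>w$. On the other hand, $\Omega(d)\leq\tau(d)\leq C(3/2)^{j+H}$. For large $x$ these two facts imply $d\notin A$. Only the terms with $k>H$ remain in \eqref{eq:X}, and hence $X_j(n)<1$. This contradicts \eqref{eq:whp}.
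\end{proof}

\section{Proof of Proposition \ref{prop:sieve}}\label{sec:sieve}

We first outline the argument. The primes up to $2K$ are handled by the condition $Q\mid n$, and those between $2K$ and $w$ by Brun's pure sieve. For the larger primes we attach a one-dimensional Selberg weight to each $n+k$. These $K$ weights interact only through primes that occur in two of them, and such coincidences cost a factor of about $1/w$. By \eqref{eq:params},
\begin{align}\label{eq:wbig}
Q(\log x)^{O(K)}=w^{o(1)},
\end{align}
so we can afford to estimate all the interactions trivially. The problem then reduces to two explicit one-dimensional sums.

Let $\mathcal N$ be the set of multiples $n$ of $Q$ such that $(n+1)\cdots(n+K)$ has no prime factor in $(2K,w]$. Every positive $n\in\mathcal N$ satisfies part \eqref{s1} of the proposition. The set $\mathcal N$ is periodic, with density
\begin{align*}
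\rho=\frac1Q\prod_{2K<p\leq w}\Big(1-\frac Kp\Big)=w^{-o(1)}.
\end{align*}
Write $\rho(b,q)$ for the density of $\{n\in\mathcal N:n\equiv b\pmod q\}$. If $q$ is rough, then $\rho(b,q)=\rho/q$.

\begin{lemma}\label{lem:brun}
Fix $\kappa>0$. Uniformly for $q\leq x^{1-\kappa}$ and all $b$,
\begin{align*}
\#\{n\in\mathcal N\cap(x,2x]:n\equiv b\ (\mathrm{mod}\ q)\}=x\rho(b,q)+O\Big(\frac{x}{qw}\Big).
\end{align*}
\end{lemma}

\begin{proof}
We may assume that $\rho(b,q)>0$, as the set is otherwise empty. We must then sift one residue class modulo $[Q,q]$ by the primes in $(2K,w]$ that do not divide $q$, each of which removes $K$ classes. Let $V=\lceil\log w\rceil$. If $s$ of these primes divide $(n+1)\cdots(n+K)$, then
\begin{align*}
\Big|\mathbf 1_{s=0}-\sum_{i<V}(-1)^i\binom si\Big|\leq\binom sV.
\end{align*}
We apply this both on $(x,2x]$ and on a complete period. The difference between the count and $x\rho(b,q)$ is then
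\begin{align*}
\ll\frac xq\cdot\frac{1}{V!}\Big(\sum_{p\leq w}\frac Kp\Big)^V+(1+Kw)^V.
\end{align*}
The sum over $p$ is $O(K\log\log w)=o(V)$, so the first term is $O(x/(qw))$. The second term is $x^{o(1)}$.
\end{proof}

Put $\theta_k=3/(2u_k)$ and $\kappa=\frac14-\sum_k\theta_k>0$. Let $R_k=x^{\theta_k}$ and $D=2\sqrt x$. A star on a sum means that all its variables are rough. Define
\begin{align*}
H_1(y)=\sideset{}{^*}\sum_{m\leq y}\frac1m,\qquad H_2(y)=\sideset{}{^*}\sum_{m\leq y}\frac{\tau(m)}m,\qquad\lambda_k(d)=\mu(d)H_2(R_k/d).
\end{align*}
Thus $\lambda_k(d)\ll(\log x)^2$, and $\lambda_k(d)=0$ for $d>R_k$. We choose $n\in\mathcal N\cap(x,2x]$ with probability proportional to
\begin{align*}
\nu(n)=\prod_{k\leq K}\Big(\,\sideset{}{^*}\sum_{d\mid n+k}\lambda_k(d)\Big)^2.
\end{align*}
The two one-dimensional sums are
\begin{align*}
I_k=\sideset{}{^*}\sum_{d,e}\frac{\lambda_k(d)\lambda_k(e)}{[d,e]},\qquad J_k=\sideset{}{^*}\sum_{m\leq D}\ \sideset{}{^*}\sum_{d,e}\frac{\lambda_k(d)\lambda_k(e)}{[d,e,m]}.
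\end{align*}

\begin{lemma}\label{lem:IJ}
Uniformly for $k\leq K$ we have $I_k\geq1$ and $2J_k=(1+o(1))(u_k+1)I_k$.
\end{lemma}

We finish the proof of the proposition before proving the lemma.

\subsection{Separating the variables}

In this subsection all sums over $n$ run over $\mathcal N\cap(x,2x]$. At most $\tau(q)^3$ triples have least common multiple $q$, so
\begin{align}\label{eq:crude}
\sum_{d,e,m\leq x}\frac1{[d,e,m]}\ll(\log x)^8,\qquad\sum_{\substack{d,e,m\leq x\\ p\mid[d,e,m]}}\frac1{[d,e,m]}\ll\frac{(\log x)^8}p.
\end{align}

Let $Z=\sum_n\nu(n)$. On expanding the squares we obtain a sum over $(d_k,e_k)_{k\leq K}$, with the conditions $q_k\mid n+k$, where $q_k=[d_k,e_k]$. As the $q_k$ are rough and $w>K$, these conditions are incompatible unless the $q_k$ are pairwise coprime. In that case they define one residue class to the rough modulus $q=\prod_kq_k\leq x^{1/2-2\kappa}$, and Lemma \ref{lem:brun} applies. By \eqref{eq:crude}, its error terms add up to $O(x(\log x)^{O(K)}/w)$. In the main term we restore the tuples in which two of the $q_k$ share a prime. By \eqref{eq:crude} again, this costs
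\begin{align*}
\ll xK^2(\log x)^{O(K)}\sum_{p>w}\frac1{p^2}.
\end{align*}
Both errors are $O(xw^{-1/2})$ by \eqref{eq:wbig}. Lemma \ref{lem:IJ} now gives
\begin{align}\label{eq:Z}
Z=x\rho\prod_{k\leq K}I_k+O(xw^{-1/2})=(1+o(1))x\rho\prod_{k\leq K}I_k\geq xw^{-o(1)}.
\end{align}
In particular, the random integer $n$ is well defined.

Next let $k\leq K$. Since $n/k+1$ is rough and smaller than $D^2$, we have
\begin{align*}
\tau(n/k+1)\leq2\sideset{}{^*}\sum_{m\leq D}\mathbf 1_{m\mid n+k}.
\end{align*}
We repeat the computation with $q_k=[d_k,e_k,m]$ for this one value of $k$. The moduli are at most $2x^{1-2\kappa}$, so Lemma \ref{lem:brun} still applies, and we get
\begin{align*}
\sum_n\nu(n)\tau(n/k+1)\leq2x\rho J_k\prod_{\substack{i\leq K\\ i\neq k}}I_i+O(xw^{-1/2}).
\end{align*}
Part \eqref{s2} follows from \eqref{eq:Z} and Lemma \ref{lem:IJ}.

Now let $K<k\leq(\log x)^2$. We use $\tau(n+k)\leq2\sum_{m\leq D}\mathbf 1_{m\mid n+k}$, and write $m=m_1m_2$, where $m_2$ is rough and $m_1$ has no prime factor exceeding $w$. Since $k<w$, there is no contribution unless $m_2,q_1,\ldots,q_K$ are pairwise coprime. In that case the relevant density is $\rho(-k,m_1)/(m_2q)$. As $\rho(-k,m_1)\leq1/m_1$, the errors are estimated just as before, and
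\begin{align*}
\sum_n\nu(n)\tau(n+k)\leq2x\prod_{i\leq K}I_i\sum_{m\leq D}\frac{\rho(-k,m_1)}{m_2}+O(xw^{-1/2}).
\end{align*}
The density $\rho(-k,m_1)$ vanishes unless $(m_1,Q)\mid k$. Since $(1-K/p)^{-1}\leq2$ for $p>2K$, the Chinese remainder theorem gives
\begin{align*}
\rho(-k,m_1)\leq\rho\,\frac{k\,2^{\omega(m_1)}}{m_1}.
\end{align*}
Hence $\EE\,\tau(n+k)\ll k(\log x)^2$ in this range. For $k>(\log x)^2$ we use the trivial bound $\tau(n+k)\leq2x+k$. Since $(2/3)^K$ is smaller than any fixed negative power of $\log x$, we obtain part \eqref{s3}.

Finally, $\lfloor w\rfloor$ is coprime to every rough modulus $q$. Expanding $\nu$, taking absolute values, and discarding the condition $n\in\mathcal N$, we find
\begin{align*}
\sum_{\lfloor w\rfloor\mid n}\nu(n)\ll\frac xw(\log x)^{O(K)}=o(Z).
\end{align*}
This is part \eqref{s4}.

\subsection{Evaluating the sums $I_k$ and $J_k$}

\begin{proof}[Proof of Lemma \ref{lem:IJ}]
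We drop the subscript $k$, and put
\begin{align*}
\Delta=\prod_{p\leq w}\Big(1-\frac1p\Big),\qquad L=\log R,\qquad E=(\log w)^4.
\end{align*}
Since $\Delta\gg1/\log w$ and $\theta_k\gg K^{-2}$, we have $\Delta L\gg(\log x)/(\log\log x)^8$. An error of size $E(\log x)^2$ is therefore $o((\Delta L)^3)$.

We begin with $H_1$ and $H_2$. For $z>0$ and $0<s\leq1$,
\begin{align*}
\sum_{m\leq z}\frac1m=\log z+\gamma+O(z^{-s}/s).
\end{align*}
Take $s=1/\log w$ and $z=y/r$, multiply by $\mu(r)/r$, and sum over the divisors $r$ of $\prod_{p\leq w}p$. As $\prod_{p\leq w}(1+p^{s-1})\ll(\log w)^3$, this gives
\begin{align}\label{eq:H1}
H_1(y)=\Delta\log y+c+O(Ey^{-1/\log w})\qquad(y\geq1),
\end{align}
where $c=\sum_r\mu(r)(\gamma-\log r)/r\ll(\log w)^2$ does not depend on $y$. Partial summation in $H_2(y)=\sum^*_{m\leq y}H_1(y/m)/m$ then yields
\begin{align}\label{eq:H2}
H_2(y)=\tfrac12(\Delta\log y)^2+O(E\log x)\qquad(1\leq y\leq x).
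\end{align}
Let $\mu_2=\mu*\mu$. The identities $\mu*\tau=1$, $\mu_2*\tau=\mathbf 1_{\{1\}}$ and $(\mu_2\log)*\tau=-2\Lambda$ show that, for $y\geq1$,
\begin{align}
\sideset{}{^*}\sum_a\frac{\mu(a)}aH_2(y/a)&=H_1(y),\qquad\sideset{}{^*}\sum_a\frac{\mu_2(a)}aH_2(y/a)=1,\label{eq:conv1}\\
\sideset{}{^*}\sum_a\frac{\mu_2(a)\log a}aH_2(y/a)&=-2\sideset{}{^*}\sum_{m\leq y}\frac{\Lambda(m)}m=-2\log y+O(\log w).\label{eq:conv2}
\end{align}

In $I$ and $J$ we write $d=ga$ and $e=gb$ with $g=(d,e)$. The sums then run over rough $g,a,b$ with $gab$ squarefree, and
\begin{align*}
[d,e]=gab,\qquad\lambda(d)\lambda(e)=\mu(a)\mu(b)H_2(R/ga)H_2(R/gb).
\end{align*}
If $gab$ is not squarefree, then it is divisible by $p^2$ for some $p>w$. In the sums below such triples contribute $O((\log x)^{O(1)}/w)=o(1)$, so we may include them. By \eqref{eq:conv1}, \eqref{eq:H1} and partial summation,
\begin{align}\label{eq:I}
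I=\sideset{}{^*}\sum_{g\leq R}\frac{H_1(R/g)^2}g+o(1)=\frac{(\Delta L)^3}3+O(E(\log x)^2).
\end{align}
In particular $I\geq1$.

To treat $J$, define $Y$ by $\Delta Y=\Delta\log D+c$, so that $Y=\frac12\log x+O((\log w)^3)$. Let $q\leq R^2$ be rough and squarefree. For $h\mid q$ we have $D/h\geq x^{2\kappa}$ and $\varphi(h)/h=1+O((\log x)/w)$. Since $(q,m)=\sum_{h\mid(q,m)}\varphi(h)$, it follows from \eqref{eq:H1} that
\begin{align*}
\sideset{}{^*}\sum_{m\leq D}\frac1{[q,m]}&=\frac1q\sum_{h\mid q}\frac{\varphi(h)}hH_1(D/h)\\
&=\frac{\Delta\tau(q)}q\Big(Y-\frac{\log q}2\Big)+O\Big(\frac{\tau(q)(\log x)^2}{qw}\Big).
\end{align*}
The error term contributes $o(1)$ to $J$. We have $\mu(a)\tau(a)=\mu_2(a)$ for squarefree $a$, and so
\begin{align*}
J=\Delta\sideset{}{^*}\sum_{g,a,b}\frac{\tau(g)\mu_2(a)\mu_2(b)}{gab}H_2\Big(\frac R{ga}\Big)H_2\Big(\frac R{gb}\Big)\Big(Y-\frac{\log(gab)}2\Big)+o(1).
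\end{align*}
We sum over $a$ and $b$ by \eqref{eq:conv1} and \eqref{eq:conv2}, and then over $g$ by \eqref{eq:H2}:
\begin{align*}
J&=\Delta\sideset{}{^*}\sum_{g\leq R}\frac{\tau(g)}g\Big(Y-\frac{\log g}2+2\log\frac Rg+O(\log w)\Big)+o(1)\\
&=\Delta^3\int_0^Lv\Big(\frac{\log x}2-\frac v2+2(L-v)\Big)dv+O(E(\log x)^2)\\
&=(\Delta L)^3\Big(\frac1{4\theta}+\frac16\Big)+O(E(\log x)^2).
\end{align*}
Comparison with \eqref{eq:I} gives $2J/I=(1+o(1))(\frac3{2\theta}+1)=(1+o(1))(u+1)$.
\end{proof}

This completes the proofs of Theorems \ref{thm:large} and \ref{thm:Omega}.

\section{Proof of Theorem \ref{thm:cond}}\label{sec:cond}

Conjecture \ref{conj:HL} enters only through the following statement.

\begin{proposition}\label{prop:primes}
Assume Conjecture \ref{conj:HL}. For every large real $x$ one can choose an integer $n=n(x)\in(x,2x]$ so that, for each fixed positive integer $h$:
\begin{enumerate}
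\item\label{p1} $h\mid n$ and $n/h+1$ is prime, once $x$ is large,
\item\label{p2} $\sum_{k\geq1}2^{-k}|\tau(n/h+k)-2\tau(k)|=o(1)$.
\end{enumerate}
\end{proposition}

We write $E_t=\sum_{k\geq1}\tau(k)/t^k=\sum_{d\geq1}1/(t^d-1)$, and note that
\begin{align*}
E_2<1.61,\qquad E_3<0.683,\qquad E_t<\tfrac12\quad(t\geq4).
\end{align*}
We also use the fact that, if $A$ is finite, then the denominator of $\alpha_t(A)$ is coprime to $t$.

\subsection{The base $2$}

We show that the greedy algorithm cannot fail at a late stage, because a failure would force $T(n)>1$ throughout a dyadic interval.

\begin{proof}[Proof of Theorem \ref{thm:cond}(2) assuming Proposition \ref{prop:primes}]
Write $v_d=1/(2^d-1)$, and let $m\geq5$ be large. For $d=1,2,\ldots$ in turn, we put $d$ in $A$ if doing so keeps the sum of the chosen $v_d$ at most $2^{-m}$. No $d\leq m$ is chosen. Whenever $d$ is rejected, the current remainder is less than $v_d$. So if infinitely many $d$ are rejected, then $\alpha_2(A)=2^{-m}$, and $A$ is infinite because the denominator is even.

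Suppose instead that there is a last rejected integer $D\geq m$. The remainder $r$ at that stage satisfies $2^{-D}<\sum_{d>D}v_d\leq r<v_D$. Let $F$ consist of $D$ and the elements of $A$ below $D$. Then all elements of $F$ lie between $m$ and $D$, and
\begin{align*}
\alpha_2(F)=2^{-m}+\varepsilon,\qquad0<\varepsilon=v_D-r<v_D-2^{-D}=2^{-D}v_D.
\end{align*}
Define $f$ and $T$ as in \eqref{eq:T}, with $t=2$ and $a_d$ the indicator function of $F$. Let $D\leq n<2D$. The term $d=D$ in \eqref{eq:T} shows that $T(n)\geq2^{n-D}v_D>2^n\varepsilon$, while $T(n)\equiv2^n\varepsilon\pmod1$ by \eqref{eq:Tcong}. Hence
\begin{align}\label{eq:Tbig}
T(n)>1\qquad(D\leq n<2D).
\end{align}

Now take $n=n(D-\frac12)$ from Proposition \ref{prop:primes}. Then $D\leq n<2D$, and $12\mid n$ if $m$ is large. For each $k\geq1$, the divisor $n+k$ of $n+k$ is too large to lie in $F$. For $k\leq4$, the divisors of $k$ divide $n+k$ and are too small to lie in $F$. Therefore
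\begin{align*}
T(n)\leq\sum_{k\geq1}\frac{\tau(n+k)-1}{2^k}-\sum_{k\leq4}\frac{\tau(k)}{2^k}=2E_2-1-\frac{23}{16}+o(1)
\end{align*}
as $D\to\infty$. Since $2E_2-\frac{39}{16}<0.79$ and $D\geq m$, this contradicts \eqref{eq:Tbig} for large $m$.
\end{proof}

The proof shows, without any conjecture, that part (2) of the theorem holds as soon as every interval $D\leq n<2D$ with $D$ large contains a multiple $n$ of $12$ with $\sum_{k\geq1}\tau(n+k)/2^k\leq55/16$.

\subsection{The bases $t\geq3$}

Here we show that one rational subseries produces another, of a special kind. Every rational number can be written as $\beta+\beta'$, where $\beta\in\ZZ[1/t]$ and the denominator of $\beta'$ is coprime to $t$.

\begin{lemma}\label{lem:dual}
Assume the conclusion of Proposition \ref{prop:primes}. Let $t\geq3$, let $A$ be infinite, and suppose that $\alpha_t(A)=\beta+\beta'$ as above. Then there is an infinite set $B$ with $\alpha_t(B)\equiv-\beta\pmod1$.
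\end{lemma}

\begin{proof}
Define $f$ and $T$ as in \eqref{eq:T}, with $a_d$ the indicator function of $A$. Since $A$ is infinite,
\begin{align}\label{eq:T0}
T(n)-T(0)=\sum_{d\in A}\frac{t^{\,n\bmod d}-1}{t^d-1}>0\qquad(n\geq1).
\end{align}
Let $n=n(x)$. By a diagonal argument, we may let $x\to\infty$ along a sequence on which, for every pair of positive integers $h,k$, the number $a_{n/h+k}$ is eventually equal to a constant $b_h(k)\in\{0,1\}$.

Fix $h$ and $k$. For large $x$ we have $n/h+k=kp$ with $p=n/(hk)+1$ a prime larger than $k$. The divisors of $kp$ are the divisors of $k$, together with the numbers $(k/m)p=n/(hm)+k/m$ for $m\mid k$. So, eventually,
\begin{align*}
f(n/h+k)-f(k)=\sum_{m\mid k}b_{hm}(k/m).
\end{align*}
Part \eqref{p2} of Proposition \ref{prop:primes} controls the tails of the sum over $k$, and therefore
\begin{align*}
T(n/h)-T(0)\longrightarrow S_h\coloneqq\sum_{m,i\geq1}\frac{b_{hm}(i)}{t^{mi}}.
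\end{align*}
Any fixed integer eventually divides $n/h$. By \eqref{eq:Tcong}, the left side is thus eventually congruent to $-\beta$ modulo $1$, and hence eventually equal to $S_h$. Since $0\leq S_h\leq E_t<1$, all the $S_h$ have the same value $S\equiv-\beta\pmod1$, and $S>0$ by \eqref{eq:T0}.

We claim that $b_h(k)$ does not depend on $h$. If it does, take the least such $k$, and choose $h,h'$ with $b_h(k)=1$ and $b_{h'}(k)=0$. The terms with $i<k$ cancel in the equation $S_h=S_{h'}$, which may then be written as
\begin{align}\label{eq:rigid}
\sum_{\substack{m\geq1,\ i\geq k\\(m,i)\neq(1,k)}}\frac{1+b_{hm}(i)-b_{h'm}(i)}{t^{mi}}=\sum_{i\geq k}\frac1{t^i-1}-\frac2{t^k}.
\end{align}
Every term on the left is nonnegative. The right side is at most
\begin{align*}
\frac1{t^k}\Big(\frac t{t-1}\cdot\frac{t^k}{t^k-1}-2\Big),
\end{align*}
which is negative unless $t=3$ and $k=1$. In that case the right side of \eqref{eq:rigid} is $E_3-\frac23<0.017$. The term with $m=2$, $i=1$ is a multiple of $1/9$, so it vanishes, and thus $b_{2h}(1)=0$ and $b_{2h'}(1)=1$. The same reasoning applied to the pair $2h',2h$ gives $b_{4h}(1)=1$ and $b_{4h'}(1)=0$. But now the term with $m=4$, $i=1$ in \eqref{eq:rigid} equals $2/81>0.017$. This contradiction proves the claim.

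Let $B=\{k:b_1(k)=1\}$. By the claim, $\alpha_t(B)=S$. Since $S\in\ZZ[1/t]$ and $0<S<1$, the set $B$ is infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cond}(1) assuming Proposition \ref{prop:primes}]
Suppose that $A$ is infinite and $\alpha_t(A)$ is rational. Lemma \ref{lem:dual} gives an infinite set $B$ with $\alpha_t(B)\in\ZZ[1/t]$. Applying the lemma to $B$, with $\beta'=0$, we obtain an infinite set $B'$ such that $\alpha_t(B)+\alpha_t(B')$ is an integer. This integer is positive and at most $2E_t<2$, so it equals $1$. For $t\geq4$ this is impossible, as $2E_t<1$. For $t=3$ the sum exceeds $\frac12+\frac12$ if both sets contain $1$, and is at most $2E_3-\frac12<1$ otherwise.
\end{proof}

\subsection{Proof of Proposition \ref{prop:primes}}

Let $K,Q$ be as in \eqref{eq:params}, put $y=x/Q$, and consider the forms $L_k(m)=(Q/k)m+1$ for $k\leq K$. We have $\omega_{\mathcal L}(p)=0$ for $p\leq2K$ and $\omega_{\mathcal L}(p)=K$ for $p>2K$. Thus $\mathcal L$ is admissible, and
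\begin{align*}
\mathfrak S(\mathcal L)\geq\exp\Big(-\sum_{p>2K}\frac{K^2}{p^2}\Big)\geq\exp(-K).
\end{align*}
For $y<m\leq3y$ we have $\log L_k(m)=\log x+O(\log Q)$, and $K\log Q=o(\log x)$. By Conjecture \ref{conj:HL}, the number of $m\in(y,2y]$ for which all the $L_k(m)$ are prime is asymptotic to
\begin{align*}
M=\mathfrak S(\mathcal L)\frac y{(\log x)^K}=x^{1-o(1)}.
\end{align*}
Choose one such $m$ uniformly at random, and put $n=Qm$.

Let $i\geq1$ and $d\leq x^{\eta/5}$. We claim that
\begin{align}\label{eq:divprob}
\mathbb P(d\mid n+i)\ll\frac{i\,\tau(d)}d.
\end{align}
The event is empty unless $(d,Q)\mid i$. If $(d,Q)\mid i$, it means that $m=d'm'+m_0$, where $d'=d/(d,Q)$ and $m_0$ is a certain integer with $1\leq m_0\leq d'$. Apart from at most one value, $m'$ lies in $(y/d',2y/d']$. Let $\mathcal L'$ be the family of forms $L_k(d'm'+m_0)$ in the variable $m'$. Its coefficients are at most $Qd+1\leq(y/d')^\eta$, and its local factors agree with those of $\mathcal L$ at primes $p\nmid d'$. If $\mathcal L'$ is not admissible, then some prime $p\mid d'$ always divides one of the forms, and the event is empty since $p<y<L_k(m)$. If $\mathcal L'$ is admissible, then $\mathfrak S(\mathcal L')\leq2^{\omega(d')}\mathfrak S(\mathcal L)$, because $\omega_{\mathcal L}(p)\leq p/2$ for all $p$. Conjecture \ref{conj:HL} now bounds the number of relevant $m$ by $O(\tau(d)M/d'+1)$. As $d/i\leq d'\leq M$, this proves \eqref{eq:divprob}.

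By an inequality of van der Corput and Landreau \cite{Lan1989}, for each $\varepsilon>0$ there is a constant $C$ such that
\begin{align*}
\tau(N)\ll_\varepsilon\sum_{d\mid N,\ d\leq N^\varepsilon}\tau(d)^C\qquad(N\geq1).
\end{align*}
With $\varepsilon=\eta/10$, this and \eqref{eq:divprob} give $\EE\,\tau(n+i)\ll i(\log x)^{C'}$ for $i\leq x$, where $C'$ depends only on $\eta$. The same bound is trivial for $i>x$. We divide by $i^3$ and sum over $i$ to see that some value of $n$ satisfies
\begin{align}\label{eq:tail}
\tau(n+i)\ll i^3(\log x)^{C'}\qquad\text{for all }i\geq1.
\end{align}
Take this value as $n(x)$. Part \eqref{p1} holds as soon as $K\geq h$. For $k\leq K/h$, the number $n/h+k$ is $k$ times a prime larger than $k$, so $\tau(n/h+k)=2\tau(k)$. For $k>K/h$ we use $\tau(n/h+k)\leq\tau(n+hk)$ and \eqref{eq:tail}. These terms contribute
\begin{align*}
\ll_h K^32^{-K/h}(\log x)^{C'}=o(1)
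\end{align*}
to the sum in part \eqref{p2}, which completes the proof. \qed

\end{document}
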